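\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\coker}{\operatorname{coker}}
\renewcommand{\phi}{\varphi}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title{Manifolds with no topological spine in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that in every even dimension $n+2\geq 6$ there are compact manifolds, homotopy equivalent to a closed $n$-manifold, that have no topological spine, even a wild one.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed PL manifold of dimension $n\geq 3$, and let $W$ be a compact PL manifold of dimension $n+2$, both oriented. Cappell and Shaneson~\cite{CS76} proved that a homotopy equivalence $M\to W$ is homotopic to a PL embedding if $n$ is odd or $M$ is simply connected. For even $n\geq4$ and many fundamental groups, including all non-trivial abelian ones, they constructed manifolds $W\simeq M$ with no PL spine at all~\cite{CS77}. (For PL spines of $4$-manifolds, see~\cite{Mat75,LL}.)

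The obstructions in these papers depend on a regular neighborhood of the spine, and they can disappear when wild embeddings are allowed. Giffen's shift-spinning construction produces a wild spine in the example of~\cite{Mat75}, and Matsumoto~\cite{Mat79} found the same behavior in higher dimensions; see also~\cite{MV} and~\cite[Chapter 6]{DV}. This leaves open the topological form of the problem: is every homotopy equivalence $M^n\to W^{n+2}$ homotopic to a topological embedding? In this note we show that the answer is no for every even $n\geq 4$.

\begin{thm}\label{T:main}
Let $M$ be a closed connected oriented PL manifold of even dimension $n\geq4$. Suppose that some finite cover of $M$ has first Betti number at least $2$. Then there are infinitely many pairwise non-homeomorphic compact PL $(n+2)$-manifolds, simple homotopy equivalent to $M$, that have no topological spine. If $M$ is smooth, they can be taken to be smooth.
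\end{thm}

In particular, there is a compact smooth $6$-manifold $W\simeq T^4$ such that no injective continuous map from a closed manifold to $W$ is a homotopy equivalence. By~\cite{CS76}, the hypothesis that $n$ is even is necessary, and so is some hypothesis on $\pi_1(M)$. For virtually nilpotent groups, ours says exactly that $\pi_1(M)$ is not virtually cyclic. We do not decide the remaining fundamental groups, and we return to them at the end of the paper.

\section{Preliminaries}

\begin{definition}
A \emph{topological spine} of a compact manifold $W$ is a subset $S\subset W$, homeomorphic to a closed manifold, whose inclusion is a homotopy equivalence.
\end{definition}

No tameness is assumed, and from now on we just say `spine'. Using a collar, we may suppose that a spine lies in the interior of $W$. The preimage of a spine in a connected finite cover is again a spine.

\subsection{A ring of analytic functions}
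Let $K=\Q((x))$, with the $x$-adic absolute value normalized by $|x|=\frac12$, and put $t=1+x$. For $v\in\R^2$ write $|v|=|v_1|+|v_2|$, and for $v\in\Z^2$ write $s^v=s_1^{v_1}s_2^{v_2}$. Define
\[
\cA=\Big\{\sum_{v\in\Z^2}a_vs^v \;:\; a_v\in K,\ |a_v|\,2^{|v|}\to0\Big\},
\]
with the norm $\max_v|a_v|2^{|v|}$. This Banach ring has an isometric involution $f\mapsto\bar f$ that inverts $t$, $s_1$ and $s_2$. It is the algebra of rigid analytic functions on the region $\frac12\leq|s_1|,|s_2|\leq2$, an affinoid subdomain of a polydisc. We need one standard fact about such algebras: they are Noetherian and regular~\cite[\S\S6.1.1, 7.3.2]{BGR}.

Fix an integer $k\geq1$ and set
\[
\alpha=2k(t-t^{-1}),\qquad \beta=s_1-s_1^{-1}+s_2-s_2^{-1},\qquad \Delta=1+\alpha\beta,\qquad \fp=\Delta\cA .
\]
Since $\bar\Delta=\Delta$, the involution preserves $\fp$.

\begin{lemma}\label{L:prime}
The ring $\cA$ is a domain, $\fp\cap\Q[s_1^{\pm1},s_2^{\pm1}]=0$, and $\fp$ is prime. Hence $\cA_\fp$ is a discrete valuation ring with uniformizer $\Delta$.
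\end{lemma}

\begin{proof}
We have $|\alpha|=\frac12$, so $K=\Q((\alpha))$. Put
\[
A=\alpha s_1,\quad A'=-\alpha s_1^{-1},\quad B=\alpha s_2,\quad B'=-\alpha s_2^{-1}.
\]
Then $AA'=BB'=-\alpha^2$ and $\Delta=1+A+A'+B+B'$.

A non-zero $f\in\cA$ can be written as $\sum c_vA^{v_1}B^{v_2}$ with $c_v\in K$ tending to $0$. Divide by the power of $\alpha$ that makes $\max|c_v|=1$ and reduce the coefficients modulo $\alpha$. This gives a non-zero element $\ini(f)\in\Q[A^{\pm1},B^{\pm1}]$. Products of non-zero Laurent polynomials are non-zero, so $\cA$ is a domain and $\ini(fg)=\ini(f)\ini(g)$. For non-zero $f\in\Q[s_1^{\pm1},s_2^{\pm1}]$, the Laurent polynomial $\ini(f)$ is homogeneous, and so are all its factors. Since $\ini(\Delta)=1+A+B$ is not homogeneous, $f\notin\fp$.

It remains to show that $R=\cA/\fp$ is a domain. Let $\cA^\circ$ be the unit ball of $\cA$. The elements of $1+\alpha\cA^\circ$ are units of $\cA^\circ$, and
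\[
\cA^\circ/\alpha\cA^\circ=\Q[A,A',B,B']/(AA',BB').
\]
The derivations $s_i\,\partial/\partial s_i$ take $\Delta$ to $A-A'$ and $B-B'$. Modulo $\alpha$ and these two elements, $A,A',B,B'$ are nilpotent, so $\Delta$ is a unit. Therefore $\Delta$ and its two derivatives generate the unit ideal of $\cA^\circ$. It follows that $\Delta$ lies in the square of no maximal ideal of $\cA$, so $R$ is regular.

The ring $\cA^\circ/\alpha\cA^\circ$ is the coordinate ring of a union of four planes, on none of which $\Delta$ vanishes identically. Thus $\Delta$ is not a zero divisor modulo $\alpha$, and $R^\circ=\cA^\circ/\Delta\cA^\circ$ has no $\alpha$-torsion. In other words, $R^\circ\subset R=R^\circ[\alpha^{-1}]$. The ring $R^\circ/\alpha R^\circ$ is a generically reduced complete intersection, and is therefore reduced. It is the coordinate ring of four lines meeting in a cycle, so its only idempotents are $0$ and $1$.

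Write an idempotent of $R$ as $e=\alpha^{-j}e_0$ with $e_0\in R^\circ$ and $j\geq0$ minimal. If $j>0$, then $e_0^2=\alpha^je_0$ shows that $e_0$ is nilpotent modulo $\alpha$. So $e_0\in\alpha R^\circ$, contrary to minimality. Hence $e\in R^\circ$, and $e$ or $1-e$ is congruent to $1$ modulo $\alpha$. That element is a unit, so $e$ is $1$ or $0$. A non-zero regular Noetherian ring with no other idempotents is a domain.
\end{proof}

\subsection{Outline of the proof}
The obstruction is a version of the Fox--Milnor condition~\cite{FM}. A PL spine would give a compact homology cobordism from $\partial W$ to the boundary of a regular neighborhood, and duality would then restrict the Alexander polynomial of $\partial W$. The complement of a wild spine is not compact, and its twisted homology need not be finitely generated. We recover finiteness by completing over $\cA$. There are three steps.
\begin{enumerate}
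\item On the complement of a spine, show that a power of $t-1$ is null-homotopic up to higher order terms, by a chain homotopy whose size tends to zero at the spine.
\item Deduce that the homology of $\partial W$ with coefficients in $\cA_\fp$ has even length.
\item Construct manifolds for which this length, computed in a finite cover, is one.
\end{enumerate}
The first step combines Milnor's observation~\cite{Mil} that ordinary homology controls the action of $t-1$ with size estimates of the kind used in controlled topology~\cite{Q}. The second uses an elementary case of Serre's non-archimedean Fredholm theory~\cite{Ser}, which we prove directly. The third uses Wall's realization procedure~\cite{W}, in the manner of Cappell and Shaneson~\cite{CS74,CS77}.

\section{The complement of a spine}\label{S:complement}

In this section and the next, $W$ is a compact oriented PL $(n+2)$-manifold homotopy equivalent to a closed connected oriented $n$-manifold. We fix a surjection $\phi\colon\pi_1(W)\to\Z^2$, and a class $u\in H^1(\partial W;\Z)$ that is non-zero on the kernel of $H_1(\partial W;\Q)\to H_1(W;\Q)$. We suppose that $S\subset\operatorname{int}W$ is a spine, and put $U=W-S$. Note that $S$ is a connected orientable $n$-manifold.

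For any local system on $W$, duality gives
\begin{equation}\label{E:acyclic}
H_j(U,\partial W)\cong H_c^{n+2-j}(U)\cong H^{n+2-j}(W,S)=0 .
\end{equation}
So $u$ extends uniquely over $U$, and we represent it by a map $u\colon U\to S^1$. The kernel of $H_1(U;\Q)\to H_1(W;\Q)$ is the image of $H_2(W,U;\Q)\cong H^n(S;\Q)=\Q$. Hence $u$ is non-zero on the boundary of a generator of this group.

Let $L_N$ be the local system on $U$ with fiber $\Q[x]/(x^N)$ and monodromy $t^u$. Fix a path metric on $W$, and write $B_r(a)$ for an open ball.

\begin{lemma}\label{L:local}
For every $N\geq1$ and $\eta>0$ there is $\delta>0$ such that, for all $a\in S$, the image of
\[
H_*(B_\delta(a)-S;L_N)\longrightarrow H_*(B_\eta(a)-S;L_N)
\]
is annihilated by $x$.
\end{lemma}

\begin{proof}
Fix $a\in S$. Choose a basis of open neighborhoods $O_1\supset O_2\supset\cdots$ of $a$ in $\operatorname{int}W$ such that $O_i\cap S\cong\R^n$ and $O_{i+1}$ is null-homotopic in $O_i$. By duality,
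\[
H_j(O_i,O_i-S;\Q)\cong H_c^{n+2-j}(O_i\cap S;\Q).
\]
This vanishes for $j\neq2$, and for $j=2$ it maps isomorphically to $H_2(W,U;\Q)$. The reduced homology of the $O_i$ is zero as a pro-vector space. Hence
\[
u_*\colon\{H_*(O_i-S;\Q)\}_i\longrightarrow H_*(S^1;\Q)
\]
is an isomorphism of pro-vector spaces.

The filtration of $L_N$ by powers of $x$ has constant quotients $\Q$. By the five lemma and induction on $N$, the map $u_*$ is also a pro-isomorphism with coefficients in $L_N$. In particular, for each $i$ there is $i'$ such that the kernel of $u_*$ on $H_*(O_{i'}-S;L_N)$ dies in $O_i-S$. The homology of $S^1$ consists of the kernel and cokernel of $t-1=x$, so every multiple of $x$ lies in the kernel of $u_*$. This proves the statement at $a$. Compactness of $S$ makes $\delta$ independent of $a$.
\end{proof}

Choose a locally finite triangulation of $U$ in which the diameters of the simplices tend to zero. `Almost all' will mean all but finitely many. Any neighborhood of $S$ contains almost all simplices. Lift the metric and triangulation to the $\Z^2$-cover $\widetilde U\subset\widetilde W$ determined by $\phi$. Put $\Lambda=\Q[[x]][s_1^{\pm1},s_2^{\pm1}]\subset\cA$, and let
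\[
C=C_*(U;\Lambda),\qquad D=C_*(U,\partial W;\Lambda)
\]
be the simplicial chain complexes twisted by $\gamma\mapsto t^{u(\gamma)}s^{\phi(\gamma)}$. They are free over $\Lambda$ on the simplices of $U$, and free over $\Q[[x]]$ on the simplices of $\widetilde U$. (For $D$, omit those in the boundary.)

Call a $\Lambda$-linear map $f$ on one of these complexes \emph{local} if the diameter in $\widetilde W$ of $\sigma\cup\operatorname{supp}f(\sigma)$ tends to zero as $\sigma$ runs through lifts of the simplices of $U$, one lift for each. The boundary map is local, as is any map that vanishes on almost all simplices. Sums and composites of local maps are local. Since each simplex has positive distance from $S$, it occurs in $f(\sigma)$ for only finitely many $\sigma$. So a local map $f$ has a conjugate transpose $f^*$ acting on finite cochains, and $f^*$ is again local.

\begin{proposition}\label{P:homotopy}
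Let $m=n+3$. There are local maps $h\colon D_*\to D_{*+1}$ and $e\colon D_*\to D_*$ such that
\[
\partial h+h\partial=x^m(1+xe).
\]
\end{proposition}

\begin{proof}
We first work in $C/x^{m+1}C$. By induction on $j$ we construct local maps $h_j$, defined on simplices of dimension at most $j$, such that
\[
(\partial h_j+h_j\partial)\sigma=x^{j+1}\sigma
\]
for almost all such $\sigma$. Start with $h_{-1}=0$. Given $h_{j-1}$, the chain
\[
z_\sigma=x^j\sigma-h_{j-1}\partial\sigma
\]
is a cycle for almost all $j$-simplices $\sigma$. Its diameter and its distance from $S$ tend to zero. Small balls lift to $\widetilde W$, so Lemma~\ref{L:local} shows that $xz_\sigma$ bounds a singular chain in $\widetilde U$, contained in a ball about $\sigma$ whose radius tends to zero. It therefore bounds a simplicial chain $w_\sigma$ in the subcomplex generated by the simplices meeting that ball. The diameters of these subcomplexes also tend to zero. Set $h_j\sigma=w_\sigma$, set $h_j=0$ on the finitely many exceptional $j$-simplices, and set $h_j=xh_{j-1}$ in lower dimensions. This completes the induction.

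Change $h_{n+2}$ to be zero on $\partial W$. It then induces a local map $h'$ on $D/x^{m+1}D$, and the chain map
\[
\kappa=x^m-\partial h'-h'\partial
\]
vanishes on almost all simplices. By~\eqref{E:acyclic}, the complex $D/xD=C_*(U,\partial W;\Q[\Z^2])$ is acyclic. Hence so is $D/x^{m+1}D$. As a bounded complex of free $\Lambda/x^{m+1}\Lambda$-modules, it has a chain contraction $c$. The map $h'+c\kappa$ is local, and
\[
\partial(h'+c\kappa)+(h'+c\kappa)\partial=x^m .
\]
Lift its matrix entries to $\Q[[x]]$, lifting zero to zero, and call the result $h$. Then $\partial h+h\partial-x^m$ is local and divisible by $x^{m+1}$, as required.
\end{proof}

\section{The parity obstruction}

The \emph{total length} of a graded module is the sum of the lengths of its graded pieces.

\begin{proposition}\label{P:parity}
Let $W$, $\phi$ and $u$ be as in Section~\ref{S:complement}. If $W$ has a spine, then $H_*(\partial W;\cA_\fp)$, with coefficients twisted by $t^us^\phi$, has finite and even total length.
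\end{proposition}

\subsection{Completed chains}
Choose a continuous $\Z^2$-equivariant map $p\colon\widetilde W\to\R^2$, and let $p(\sigma)$ be its value at the barycenter of $\sigma$. Let $\widehat C$ be the space of sums $\sum a_\sigma\sigma$ over the simplices of $\widetilde U$ such that
\[
a_\sigma\in K,\qquad |a_\sigma|\,2^{|p(\sigma)|}\to0 .
\]
Give it the norm $\max|a_\sigma|2^{|p(\sigma)|}$. Define $\widehat D$ in the same way. Let $D^*$ be the complex of finite cochains on $(U,\partial W)$, which has the same basis as $D$ and differential $\partial^*$, and let $\widehat D^*$ be its completion.

Choose one lift of each simplex of $U$ so that $p$ is bounded on the chosen lifts. This identifies each completion with a module of null sequences in $\cA$. It also gives a pairing
\[
\langle\xi,c\rangle=\sum_i\bar\xi_ic_i\in\cA,\qquad \xi\in\widehat D^*,\ c\in\widehat D .
\]

The \emph{displacement} of a $\Lambda$-linear map $f$ is the supremum of $|p(\sigma)-p(\tau)|$ over pairs such that $\tau$ occurs in $f(\sigma)$. The coefficients of $f$ lie in $\Q[[x]]$ and so have absolute value at most $1$. By the ultrametric inequality, a map of displacement at most $\rho$ extends to an $\cA$-linear operator on the completions of norm at most $2^\rho$. Since $p$ is uniformly continuous, this applies to every local map $f$ and to $f^*$, and we have $\langle f^*\xi,c\rangle=\langle\xi,fc\rangle$.

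Write $a_j$ and $b_j$ for the lengths of $H_j(\widehat D)_\fp$ and $H^j(\widehat D^*)_\fp$.

\begin{lemma}\label{L:dual}
These lengths are finite, and $b_{j+1}=a_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $T=\partial h+h\partial=x^m(1+xe)$ be the chain map of Proposition~\ref{P:homotopy}. Fix a degree $j$. Since $e$ is local, we can write $e=e'+e''$, where $e'$ has displacement at most $\frac12$ and $e''$ vanishes outside a finite set $I$ of simplices of $U$. Then $\|xe'\|\leq2^{-1/2}<1$. So $G=1+xe'$ is invertible on $\widehat D_j$, and likewise $G^*$ is invertible on the completed cochains.

Separate the coordinates in $I$ from the others. The operator $xG^{-1}e''$ vanishes on the others, so
\[
1+xG^{-1}e''=\begin{pmatrix}P&0\\Y&1\end{pmatrix}
\]
for a finite square matrix $P$ over $\cA$. Consequently
\begin{equation}\label{E:factor}
T=x^mG\begin{pmatrix}P&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\Y&1\end{pmatrix}.
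\end{equation}
The outer factors and their adjoints are invertible. Expanding $G^{-1}$ as a geometric series shows that all coefficients of the entries of $P-1$ lie in $x\Q[[x]]$. The same is then true of $\det P-1$, so $\det P\neq0$.

It follows from~\eqref{E:factor} that $T$ and $T^*$ are injective, with cokernels
\[
Q_j\cong\coker P,\qquad Q^j\cong\coker P^* .
\]
These have finite length after localization at $\fp$. As $j$ varies, they form a chain complex $Q_\bullet$ and a cochain complex $Q^\bullet$.

Let $F$ be the fraction field of $\cA$. The formula $(\xi,c)\mapsto\langle\xi,T^{-1}c\rangle$ defines a pairing
\[
Q^j_\fp\times(Q_j)_\fp\longrightarrow F/\cA_\fp .
\]
By~\eqref{E:factor}, it is the usual pairing between $\coker P^*$ and $\coker P$. It is perfect because $\cA_\fp$ is a discrete valuation ring preserved by the involution. Since $T$ commutes with $\partial$, the two differentials are adjoint. As $F/\cA_\fp$ is an injective module, $H_j(Q_\bullet)_\fp$ and $H^j(Q^\bullet)_\fp$ have the same length.

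Finally, $T$ and $T^*$ are null-homotopic. Their long exact sequences therefore break up into
\begin{gather*}
0\to H_j(\widehat D)\to H_j(Q_\bullet)\to H_{j-1}(\widehat D)\to0,\\
0\to H^j(\widehat D^*)\to H^j(Q^\bullet)\to H^{j+1}(\widehat D^*)\to0 .
\end{gather*}
So all the lengths are finite, and $a_j+a_{j-1}=b_j+b_{j+1}$. They vanish in negative degrees, and induction on $j$ gives $b_{j+1}=a_j$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:parity}}
The complex $D^*$ is, up to signs and the reindexing $j\mapsto n+2-j$, the cellular chain complex of the cells dual to the simplices not in $\partial W$. These cells fill $U$ except for a collar. Comparison through the barycentric subdivision gives the Poincar\'e--Lefschetz equivalence $D^*\simeq C_{n+2-*}$. This equivalence, its inverse and the chain homotopies are carried by neighborhoods of bounded diameter. They have finite displacement, so they extend to the completions. Thus
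\[
H_{n+2-j}(\widehat C)\cong H^j(\widehat D^*).
\]
By Lemma~\ref{L:dual}, $H_*(\widehat C)_\fp$ and $H_*(\widehat D)_\fp$ have the same finite total length.

Since $\partial W$ is a finite complex, there is an exact sequence
\[
0\to C_*(\partial W;\cA)\to\widehat C\to\widehat D\to0 .
\]
Localize its homology sequence at $\fp$. All terms have finite length, and the lengths in a finite exact sequence have even sum. Hence the total length of $H_*(\partial W;\cA_\fp)$ is even. \qed

\section{The examples}\label{S:examples}

Let $M$ be a closed connected oriented PL manifold of dimension $n=2q\geq4$. Write $\pi=\pi_1(M)$ and $\pi_1(M\times S^1)=\pi\times\langle t\rangle$. Choose $g_1,g_2\in\pi$, and put
\[
b=g_1+g_2,\qquad \bar b=g_1^{-1}+g_2^{-1},\qquad \tau=t-t^{-1}.
\]

We use the construction in the proof of~\cite[Theorem 5.8]{W}. Let $X$ be a closed connected oriented manifold of dimension $2q+1\geq5$, and let $\Psi$ be any square matrix over $\Z[\pi_1X]$. Then one can attach $(q+1)$-handles to $X\times I$, along null-homotopic spheres, so that their cores complete to framed immersed spheres with self-intersections $\Psi_{ii}$ and intersection matrix
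\[
\lambda=\Psi+(-1)^{q+1}\Psi^* .
\]
This construction does not require $\lambda$ to be invertible. We apply it to $X=M\times S^1$, with
\[
\Psi=\begin{pmatrix}t-1&1\\0&2kb\end{pmatrix}\quad(q\text{ even}),\qquad
\Psi=\begin{pmatrix}-\tau b&1\\0&k\end{pmatrix}\quad(q\text{ odd}).
\]
The corresponding intersection matrices are
\begin{equation}\label{E:lambda}
\lambda=\begin{pmatrix}\tau&1\\-1&2k(b-\bar b)\end{pmatrix},\qquad
\lambda=\begin{pmatrix}-\tau(b-\bar b)&1\\1&2k\end{pmatrix}.
\end{equation}
Call the resulting cobordism $Z_k$ and its new boundary component $Y_k$. Viewed from either end, the handles have index $q+1\geq3$. So $\pi_1(Y_k)=\pi_1(Z_k)=\pi\times\langle t\rangle$.

\begin{proposition}\label{P:filling}
The manifold $Y_k$ bounds a compact oriented PL manifold $W_k$ that is simple homotopy equivalent to $M$. The inclusion $Y_k\to W_k$ induces the projection $\pi\times\langle t\rangle\to\pi$. If $M$ is smooth, so is $W_k$.
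\end{proposition}

\begin{proof}
The manifold $E=(M\times D^2)\cup Z_k$ is simple homotopy equivalent to $M\vee S^{q+1}\vee S^{q+1}$. The intersections and self-intersections of the two spheres in $E$ are obtained by setting $t=1$. The first sphere then has self-intersection zero. Since $\dim E=2q+2\geq6$, it is regularly homotopic to a framed embedding~\cite[Theorem 5.2]{W}. Let $W_k$ be the result of surgery on this embedding.

The trace $V$ of the surgery is simple homotopy equivalent to $M\vee S^{q+1}$, where the remaining sphere is the second one. It is also obtained from $W_k\times I$ by attaching one $(q+1)$-handle. The two spheres have intersection number $1$, so the second represents the preferred basis element of $H_{q+1}(V,W_k;\Z[\pi])$, up to sign. It follows that the composite $W_k\to V\to M$, which collapses that sphere, is a simple homotopy equivalence. The surgery does not change the boundary or the fundamental group. Every step can be done smoothly if $M$ is smooth.
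\end{proof}

\section{Proof of Theorem~\ref{T:main}}

We first choose a finite cover and the elements $g_1,g_2$. By hypothesis $\pi$ has a subgroup $\pi'$ of finite index with $b_1(\pi')\geq2$. Passing to its normal core, we may assume that $\pi'$ is normal. Let $\pi_0$ be the kernel of the conjugation action of $\pi$ on $H_1(\pi';\Q)$. Then $H_1(\pi_0;\Q)=H_1(\pi';\Q)$. So the finite group $\Gamma=\pi/\pi_0$ acts faithfully on
\[
H=H_1(\pi_0)/\text{torsion}\cong\Z^d,\qquad d\geq2 .
\]

There is a basis $e_1,\dots,e_d$ of $H$ in which no non-trivial $g\in\Gamma$ has $(1,1)$ entry equal to $0$ or $1$. Indeed, the only non-trivial scalar that can occur is $-1$. For non-scalar $g$, the $(1,1)$ entry of $J^{-1}gJ$ is a non-constant function of $J$ on the irreducible variety $SL_d$. Since $SL_d(\Z)$ is Zariski dense, one integral $J$ works for all $g$.

Let $\phi\colon\pi_0\to H\to\Z^2$ be the projection onto the first two coordinates. Choose $g_1,g_2\in\pi_0$ representing $e_1,e_2$, and use them to construct $W_k$ as in Section~\ref{S:examples}. For $g\in\Gamma$, put
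\[
\beta_g=\sum_{i=1}^2\big(s^{\phi(ge_i)}-s^{-\phi(ge_i)}\big).
\]
Then $\beta_1=\beta$. An equality $\beta_g=\beta$ forces $\phi(ge_1)$ to be $(1,0)$ or $(0,1)$. So $\beta_g\neq\beta$ for $g\neq1$.

Let $M'$, $W'_k$, $Y'_k$ and $Z'_k$ be the covers determined by $\pi_0$. Let $u\in H^1(Y'_k;\Z)$ be the projection $\pi_0\times\langle t\rangle\to\Z$. It is non-zero on $t$, which dies in $W'_k$. Thus $W'_k$, $\phi$ and $u$ satisfy the hypotheses of Section~\ref{S:complement}.

\medskip
\noindent\textbf{Claim:} $H_*(Y'_k;\cA_\fp)$ has total length one.
\medskip

Since $t-1$ is a unit in $\cA$, we have $H_*(M'\times S^1;\cA)=0$. So $H_*(Z'_k;\cA)$ is free on the lifted handles and is concentrated in degree $q+1$. The same is true of $H_*(Z'_k,Y'_k;\cA)$, with the dual handles as basis. The map from the first module to the second is the intersection matrix of $Z'_k$.

The entries of~\eqref{E:lambda} lie in $\Z[\pi_0\times\langle t\rangle]$. Hence this matrix is block diagonal, with one conjugate of $\lambda$ for each $g\in\Gamma$. Over $\cA$, the block for $g$ has a unit entry and has determinant $\pm(1+\alpha\beta_g)\neq0$. Therefore the homology of $Y'_k$ is concentrated in degree $q$, where it is
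\begin{equation}\label{E:homology}
H_q(Y'_k;\cA)\cong\bigoplus_{g\in\Gamma}\cA/(1+\alpha\beta_g).
\end{equation}
The summand for $g=1$ is $\cA/\fp$, which has length one at $\fp$. For $g\neq1$, Lemma~\ref{L:prime} gives $\beta_g-\beta\notin\fp$. So $1+\alpha\beta_g=\Delta+\alpha(\beta_g-\beta)$ is a unit in $\cA_\fp$, and this summand vanishes at $\fp$. This proves the claim.

By Proposition~\ref{P:parity}, $W'_k$ has no spine. Hence $W_k$ has none.

It remains to distinguish infinitely many of the $W_k$. Consider the character of $\pi_1(Y'_k)$ given by $s_1,s_2,t\mapsto\sqrt{-1}$, with coefficients in $\Z[\sqrt{-1},\frac12]$. Again $t-1$ is a unit, so the calculation of $H_q$ in~\eqref{E:homology} still applies. The element $\Delta$ becomes $1-16k$. This twisted homology is a direct summand of the homology of the associated $4$-fold cover of $Y'_k$, with coefficients in the same ring. Thus, for every prime $\ell$ dividing $16k-1$, some cover of $\partial W_k$ of degree $4|\Gamma|$ has $\ell$-torsion in its integral homology.

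A closed manifold has only finitely many covers of a given degree, so only finitely many primes occur in this way for it. But every odd prime divides $16k-1$ for some $k\geq1$. The $W_k$ therefore fall into infinitely many homeomorphism classes. \qed

\begin{remark}
The use of two variables is essential. A polynomial $f(s,t)$ in one variable $s$, with $f(s,1)=\pm1$, has no roots on $|s|=1$. The involution exchanges its roots inside and outside that circle, so none of its prime factors is symmetric and there is no parity condition. This is consistent with the wild spines obtained by shift-spinning along a circle. In two variables, the zero set of $\Delta$ also misses the torus $|s_1|=|s_2|=1$, but by Lemma~\ref{L:prime} it is irreducible and cannot be split in this way.

For the same reason, the method as it stands says nothing when every finite cover of $M$ has $b_1\leq1$. In particular, it does not decide whether all of the PL-spineless manifolds with finite fundamental group in~\cite{CS77} have wild spines.
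\end{remark}

\end{document}
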